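\documentclass[12pt]{article}
\usepackage{fullpage,amsmath,amssymb}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\HH{\mathbb{H}}
\def\EE{\mathcal{E}}
\def\OO{\mathcal{O}}
\def\PP{\mathcal{P}}
\def\VV{\mathcal{V}}
\def\ff{\mathrm I\!\mathrm I}
\def\Hom{\mathrm{Hom}}
\def\sgn{\mathrm{sgn}}
\def\sign{\mathrm{sign}\,}
\def\SO{\mathbf{SO}}
\def\tr{\mathrm{tr}}
\def\proof{\noindent\textbf{Proof:}\quad}
\def\pfill{\par\vskip3mm\noindent}
\def\qed{\hfill$\Box$\par\vskip2mm}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Corollary}[Lemma]{Corollary}
\newtheorem{Definition}[Lemma]{Definition}
\begin{document}
\title{About the Eta--Invariants of Hyperbolic Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
 The Pontryagin integrals of compact oriented $4k$--manifolds with connected
 hyperbolic boundary are shown to take arbitrary rational values, independently
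 of the signature. We deduce that for all $k\geq1$ every rational number is the
 $\eta$--invariant of a closed hyperbolic manifold of dimension $4k-1$. In
 particular each of these dimensions contains null--cobordant hyperbolic
 manifolds which do not bound geometrically.
\end{abstract}

\section{Introduction}
By Mostow rigidity the $\eta$--invariant of the signature operator on a closed
oriented hyperbolic manifold $M$ of dimension $4k-1$ depends only on the oriented
homotopy type of $M$. One says that $M$ bounds geometrically if it is the totally
geodesic boundary of a compact oriented hyperbolic manifold, and Long and Reid
\cite{lr} observed that this forces $\eta(M)$ to be an integer. The obstruction
is effective in dimension $3$, where Meyerhoff and Neumann \cite{mn} had shown by
hyperbolic Dehn surgery that the $\eta$--invariants are dense in $\R$. This tool
does not exist in higher dimensions. Long and Reid close their article by
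pointing out that their obstruction persists in all dimensions $4k-1$, but that
they cannot compute it and that there is no analogue of the theorem of
Meyerhoff and Neumann.

We supply this analogue in the sharper form that every rational number occurs.
The closest earlier work is that of Meyerhoff and Ruberman \cite{mr1,mr2}, who
determined how the $\eta$--invariant of a hyperbolic $3$--manifold changes under
cutting and regluing along a surface. Dai \cite{dai} recast the obstruction as a
homomorphism from a conformal cobordism group to the circle, with dense image in
dimension $3$. More recently Chen \cite{ch} used regluing along hypersurfaces to
find hyperbolic manifolds which are non--trivial in unoriented cobordism, in all
dimensions $n\geq4$ with $n\not\equiv3$ modulo $4$. Bustamante, Reyes and Riolo
\cite{brr} constructed orientable hyperbolic manifolds with non--zero torsion
Pontryagin classes. We know of no previous example of a closed hyperbolic
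manifold of dimension greater than $3$ with non--integral $\eta$--invariant.

\pfill
Our method comes from Weingart's calculation \cite{w} for the Berger spheres. One
ignores the spectrum, solves the index formula for the $\eta$--invariant, and
evaluates the interior integral on an explicit filling whose boundary has a
computable transgression form. Let $\PP$ be the group of integer polynomials in
the Pontryagin classes $p_1,\ldots,p_k$ which are homogeneous of degree $4k$.
Given a compact oriented $4k$--manifold $W$ and a Riemannian metric on
$\partial W$, extend the latter to a metric on $W$ which is a product on a
collar, and put
$$
 \pi_W(\,P\,)\;:=\;\int_WP(\,TW,\nabla^{\mathrm{collar}}\,)
 \qquad\textrm{for }P\in\PP\ .
$$
By Stokes' Theorem the resulting element $\pi_W\in\Hom(\PP,\R)$ does not depend
on the extension. Recall that a hyperbolic manifold is arithmetic of simplest
type if its fundamental group is commensurable with the integral orthogonal group
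of a quadratic form over a totally real number field, which is Lorentzian at one
real place and definite at the others.

\begin{Theorem}[Pontryagin Integrals with Hyperbolic Boundary]
\hfill\label{main}\break
 Let $k\geq1$, $r\in\Hom(\PP,\Q)$ and $\sigma\in\Z$. There is a compact oriented
 $4k$--manifold $W$ with
 $$
  \pi_W\;=\;r\qquad\qquad\sign W\;=\;\sigma
 $$
 whose boundary is a connected closed hyperbolic manifold $M$, arithmetic of
 simplest type. Such manifolds $M$ exist in infinitely many commensurability
 classes. Conversely $\pi_W$ is rational whenever all components of $\partial W$
 are arithmetic hyperbolic manifolds of simplest type.
\end{Theorem}

\noindent
The proof connects hyperbolic manifolds to round lens spaces by cobordisms whose
Pontryagin integrals and signature vanish. Section \ref{trans} provides the
transgression lemma needed to recognize such cobordisms and evaluates the lens
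spaces. Section \ref{mut} constructs two of them, the first from a reglued
hyperbolic manifold to a mapping torus, the second from the mapping torus to one
lens space for each cone point of a hyperbolic orbifold. The difficulty is that
we cannot list the cone points of a high dimensional orbifold. It is overcome in
Section \ref{arith}, where Theorem \ref{marked} singles out exactly $2^{2k-1}$
cone points in such a way that all others cancel in an alternating sum. Section
\ref{values} assembles a connected manifold and proves Theorem \ref{main}.

\pfill
The link to $\eta$--invariants is the signature theorem of Atiyah, Patodi and
Singer \cite{aps1}
\begin{equation}\label{aps}
 \eta(\,\partial W\,)\;=\;\pi_W(\,L_k\,)\;-\;\sign W
\end{equation}
in which $L_k\in\PP\otimes\Q$ is the Hirzebruch polynomial. Since $L_k\neq0$, and
since some multiple of every closed oriented $(4k-1)$--manifold is a boundary
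\cite{t}, we obtain:

\begin{Corollary}[Eta Invariants of Hyperbolic Manifolds]
\hfill\label{eta}\break
 For every $k\geq1$ the set of $\eta$--invariants of connected closed oriented
 arithmetic hyperbolic $(4k-1)$--manifolds of simplest type is exactly $\Q$.
 Every value is attained by null--cobordant manifolds in infinitely many
 commensurability classes.
\end{Corollary}

\noindent
We make no claim about irrational values for other hyperbolic manifolds. Suppose
now that $W$ is locally conformally flat with totally geodesic boundary, or has
constant curvature and arbitrary boundary. Then $\pi_W=0$ by Lemma \ref{cod}
below, so that $\eta(\partial W)\in\Z$. Choosing $M$ with $\eta(M)=\frac1d$ we
conclude:

\begin{Corollary}[Manifolds which do not Bound Geometrically]
\hfill\label{nobound}\break
 For all $k\geq1$ and $d\geq2$ there is a connected closed oriented
 null--cobordant hyperbolic $(4k-1)$--manifold $M$ with the following property.
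 Unless $d$ divides $n$, the union of $n$ equally oriented copies of $M$ is
 neither the totally geodesic boundary of a compact oriented locally conformally
 flat manifold, nor the Riemannian boundary of any compact oriented manifold of
 constant curvature. In particular $M$ does not bound geometrically.
\end{Corollary}

\section{Transgression along Codazzi Hypersurfaces}\label{trans}
The natural metrics on our cobordisms are not products near the boundary. In this
section we show that they can nevertheless be used to calculate $\pi_W$, and we
apply the same argument to lens spaces. Throughout the article $m:=2k-1$,
manifolds may be disconnected, and homology has rational coefficients.

\pfill
Let $M$ be a hypersurface in a Riemannian manifold $X$ with unit normal $\nu$ and
Weingarten map $\ff$, viewed as a $TM$--valued $1$--form. On $TX|_M=TM\oplus\R\nu$
the connections $\nabla^t:=\nabla+t\,\ff\wedge\nu$ join the Levi--Civita
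connection $\nabla^0$ of $M$, extended by making $\nu$ parallel, to the
restriction $\nabla^1$ of the Levi--Civita connection of $X$. Their curvature is
\begin{equation}\label{gc}
 R^t\;=\;R\;+\;t\,d^\nabla\ff\wedge\nu\;+\;t^2\,\ff^\sharp\otimes\ff
\end{equation}
where the first and the last term take values in the endomorphisms of $TM$.
Weingart \cite[Section 4]{w} expresses the transgression forms of this family
through $\ff$, $d^\nabla\ff$ and $R$, and evaluates them if $d^\nabla\ff$ is
covariantly closed. We need the case $d^\nabla\ff=0$, in which we call $M$ a
Codazzi hypersurface. This covers all hypersurfaces with parallel $\ff$ and, by
the Codazzi equation, all hypersurfaces in manifolds of constant curvature.

\begin{Lemma}[Vanishing of the Transgression Form]
\hfill\label{cod}\break
 On a Codazzi hypersurface the transgression form of every $P\in\PP$ along
 $\nabla^t$ vanishes. If $g$ is a metric on a compact oriented $4k$--manifold $W$
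 with Codazzi boundary, then
 $$
  \pi_W(\,P\,)\;=\;\int_WP(\,TW,\nabla^g\,)\ .
 $$
\end{Lemma}

\proof
Write $P$ as a rational polynomial in the traces of the even powers of the
curvature. Its transgression form is the integral over $t\in[0,1]$ of a sum of
products, each of which contains a factor $\tr\,((\ff\wedge\nu)(R^t)^{2j-1})$.
By (\ref{gc}) the curvature $R^t$ preserves the two summands of $TM\oplus\R\nu$,
whereas $\ff\wedge\nu$ interchanges them. So these traces vanish. For the second
statement construct the collar with the normal exponential map of $g$. The
connections $\nabla^{\mathrm{collar}}$ and $\nabla^g$ then restrict to $\nabla^0$
and $\nabla^1$ on $\partial W$, and Stokes' Theorem applies.
\qed

\begin{Definition}[Neutral Cobordism]
\hfill\break
 A compact oriented $4k$--manifold $W$ with a metric on its boundary is neutral
 if $\pi_W=0$ and $\sign W=0$. Two closed oriented Riemannian
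 $(4k-1)$--manifolds $M$ and $M'$ have the same class $[M]=[M']$ if
 $M\sqcup-M'$ is the boundary of a neutral manifold.
\end{Definition}

\noindent
Both $\pi_W$ and the signature are additive under gluing along boundary
components. Hence this is an equivalence relation, and the classes form an
abelian group under disjoint union. The signature of $W$ vanishes as soon as
$H_{2k}(\partial W)\to H_{2k}(W)$ is surjective, because the intersection form is
then zero.

The class $[M]$ depends only on the conformal class of the metric $g$. Indeed, if
$f$ is independent of $t$ near both ends of $M\times[0,1]$, then $e^{2f}(g+dt^2)$
has totally geodesic boundary. Pontryagin forms are conformally invariant
\cite{cs}, so those of this metric are pulled back from $M$ and vanish in degree
$4k$.

\pfill
Modulo $\Z$ the integral $\pi_W(P)$ is determined by the boundary. Cheeger and
Simons \cite{chs} associate to $P\in\PP$ and a euclidean vector bundle with
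metric connection over a closed oriented $(4k-1)$--manifold a number in $\R/\Z$
with three properties. It is multiplied by the degree under pull back. It changes
by the integral of the transgression form when the connection is changed. If
bundle and connection extend over a filling, it is the integral of $P$ over the
filling. We write $\widehat P[M]$ for this number in the case of
$(TM\oplus\R,\nabla^0)$, so that $\widehat P[\partial W]\equiv\pi_W(P)$ modulo
$\Z$.

For integers $w=(w_1,\ldots,w_{2k})$ prime to $N\geq2$ let $S_N(w)$ be the
quotient of the round sphere $S^{4k-1}\subset\C^{2k}$, oriented as the boundary
of the ball, by the group $\mu_N$ of $N$--th roots of unity acting with weights
$w$. Let $P(w)$ be the value of $P$ when $p_i$ is replaced by the $i$--th
elementary symmetric function of $w_1^2,\ldots,w_{2k}^2$. The following formula
is classical, compare \cite{m,chs}. We include a proof to fix the conventions.

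\begin{Lemma}[Chern--Simons Numbers of Lens Spaces]
\hfill\label{lens}\break
 For every $P\in\PP$ we have
 $\;w_1\cdots w_{2k}\;\widehat P[\,S_N(w)\,]\;\equiv\;-\frac1N\,P(w)\;$
 modulo $\Z$.
\end{Lemma}

\proof
The lens space is a Codazzi hypersurface in the flat manifold
$(\C^{2k}\setminus0)/\mu_N$. By Lemma \ref{cod} we may replace $\nabla^0$ by the
flat connection on $(S^{4k-1}\times\C^{2k})/\mu_N$. The map $z_j\mapsto
z_j^{w_j}$, read as $\bar z_j^{|w_j|}$ for negative $w_j$, induces after
normalization a map $S_N(1,\ldots,1)\to S_N(w)$ of degree $w_1\cdots w_{2k}$. It
pulls the flat bundle back to $\bigoplus\lambda^{w_j}$, where $\lambda$ is the
flat line bundle of weight one.

Now $S_N(1,\ldots,1)$ bounds the disc bundle $D$ of $\OO(-N)$ over $\C P^{2k-1}$,
and $\lambda$ extends to $D$ as the pull back of $\OO(1)$. Extend its connection
so that it is flat near $\partial D$. The Chern form $c$ then has compact support
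in the interior and represents the hyperplane class $x$. The map
$H^2(D,\partial D;\R)\to H^2(D;\R)$ is an isomorphism taking the Thom class to
$-Nx$. Hence $c$ represents $-\frac1N$ times the Thom class, and
$\int_Dc^{2k}=-\frac1N$. The claim follows, because the total Pontryagin form of
$\bigoplus\lambda^{w_j}$ is $\prod(1+w_j^2c^2)$.
\qed

\section{Mutations and Mapping Tori}\label{mut}
In this section we construct the two neutral cobordisms which lead from
hyperbolic manifolds to lens spaces. The first is a higher dimensional version of
the cutting and pasting formula of Meyerhoff and Ruberman \cite{mr1,mr2}. The
second is a geometric form of the relation between $\eta$--invariants and
isolated fixed points in \cite{aps2}.

\pfill
Let $\tau$ be an orientation preserving isometry of a closed oriented hyperbolic
$2m$--manifold $\Sigma$. The mapping torus $\Sigma_\tau$ is the Riemannian product
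$\Sigma\times[0,T]$ with $(x,T)$ identified with $(\tau x,0)$. Its class does not
depend on $T$. In fact the flat $\Sigma$--bundle with monodromy $\tau$ over an
annulus with geodesic boundary is neutral, because the product of a hyperbolic
manifold and a surface has no Pontryagin forms of positive degree. Using a
hemisphere instead of the annulus we see that $[\Sigma\times S^1]=0$. Moreover
$[\Sigma_{\tau^{-1}}]=-[\Sigma_\tau]$.

Suppose that $\Sigma$ is embedded as a totally geodesic hypersurface in a closed
oriented hyperbolic manifold $M$. The orientations determine its positive side.
Cutting $M$ along $\Sigma$ and gluing the point $x$ on the negative side to
$\tau x$ on the positive side produces another closed oriented hyperbolic
manifold, the mutant $M^\tau$.

\begin{Lemma}[Class of a Mutant]
\hfill\label{mutant}\break
 If $H_m(\Sigma)\to H_m(M)$ is injective, then $[M^\tau]=[M]+[\Sigma_\tau]$.
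\end{Lemma}

\proof
Near $\Sigma$ the metric is $dr^2+\cosh^2r\,g_\Sigma$. After a conformal change
depending only on the distance to $\Sigma$ we may assume that $M$ contains a
Riemannian product $\Sigma\times[-\varepsilon,\varepsilon]$. This affects neither
$[M]$ nor $[M^\tau]$. Let $D$ be a small round open disc about $(0,\frac12)$ in
$[-\varepsilon,\varepsilon]\times[0,1]$, and let $J$ be the vertical segment from
the top of $D$ to $(0,1)$. Remove $\Sigma\times D$ from $M\times[0,1]$, cut along
$\Sigma\times J$ and reglue by $\tau$. We obtain a manifold $W$ with
$$
 \partial W\;=\;M^\tau\;\sqcup\;-M\;\sqcup\;-\Sigma_\tau\ .
$$
It is locally isometric to $M\times\R$ and its boundary has parallel second
fundamental form. Thus $\pi_W=0$ by Lemma \ref{cod}.

The punctured rectangle retracts to the union of its bottom, its two sides, the
circle $\partial D$ and the vertical segment from the bottom to $\partial D$. It
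follows that $W$ is homotopy equivalent to $M\cup_\Sigma\Sigma_\tau$. In the
Mayer--Vietoris sequence
$$
 H_{2k}(M)\oplus H_{2k}(\Sigma_\tau)\;\longrightarrow\;H_{2k}(W)
 \;\longrightarrow\;H_m(\Sigma)\;\longrightarrow\;H_m(M)\oplus H_m(\Sigma_\tau)
$$
the last map is injective. So the first is surjective and $\sign W=0$.
\qed

\begin{Lemma}[Class of a Mapping Torus]
\hfill\label{torus}\break
 Let $\Gamma$ be a discrete cocompact group of orientation preserving isometries
 of $\HH^{2m}$ whose non--trivial elements have at most one fixed point. Let
 $\phi:\Gamma\to\Z_N$ be a surjective homomorphism which is injective on every
 stabilizer $\Gamma_x$. Put $\Sigma:=\HH^{2m}/\ker\phi$, and let $\tau$ be induced
 by an element of $\phi^{-1}(-1)$. Then
 $$
  [\,\Sigma_\tau\,]\;=\;\sum_x\,[\;S(\,T_x\HH^{2m}\oplus\C\,)/\Gamma_x\;]\ .
 $$
 Here $x$ runs over the orbits with $\Gamma_x\neq1$, the letter $S$ denotes the
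 unit sphere, and $\gamma\in\Gamma_x$ acts on $\C$ by $e^{2\pi i\phi(\gamma)/N}$.
\end{Lemma}

\proof
Let $\gamma\in\Gamma$ rotate the unit hemisphere $S^2_+$ about its pole $n$ through
the angle $2\pi\phi(\gamma)/N$. The orbifold
$$
 U\;:=\;(\,\HH^{2m}\times S^2_+\,)/\Gamma\;=\;(\,\Sigma\times S^2_+\,)/\Z_N
$$
has totally geodesic boundary $\Sigma_\tau$. Its singular points are the finitely
many points $(x,n)$ with $\Gamma_x\neq1$. In hyperboloid coordinates $(\xi_0,\xi)$
centered at $x$ the map $(\xi_0,\xi;y)\mapsto(\xi,y)/\xi_0$ is a conformal
embedding of $\HH^{2m}\times S^2$ into $S^{4k}$, equivariant under
$\SO(2m)\times\SO(2)$. So $U$ is locally conformally flat, and stereographic
projection provides a conformal chart about $(x,n)$ in which $\Gamma_x$ acts
linearly. We change the metric conformally to make it flat near the singular
points and remove small open cones about them. The remaining manifold $W$ is a
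cobordism between $\Sigma_\tau$ and rescaled copies of the lens spaces in the
statement. It is locally conformally flat with Codazzi boundary, hence $\pi_W=0$.

Lens spaces are rational homology spheres, so $H_{2k}(W)\cong H_{2k}(U)$. The map
$H_{2k}(\Sigma\times S^1)\to H_{2k}(\Sigma\times S^2_+)$ is surjective and remains
so on $\Z_N$--coinvariants. Therefore $H_{2k}(\Sigma_\tau)$ maps onto $H_{2k}(W)$
and $\sign W=0$.
\qed

\section{Arithmetic Orbifolds with Marked Cone Points}\label{arith}
The summand at $x$ in Lemma \ref{torus} depends only on the restriction of $\phi$
to $\Gamma_x$. We will therefore perturb $\phi$ in $m$ directions
$\psi_1,\ldots,\psi_m$, chosen so that only a known set of cone points is affected
by all of them. It is essential that the size of this set is independent of $N$,
since an uncontrolled multiplicity could cancel the denominator in Lemma
\ref{lens}.

\pfill
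Fix a positive multiple $R$ of $105$ and put $\zeta:=e^{2\pi i/R}$. The totally real
field $K:=\Q(\zeta+\bar\zeta)\neq\Q$ has ring of integers
$\OO:=\Z[\zeta+\bar\zeta]$. The ring $\Lambda:=\Z[\zeta]\subset\C$ is a free
$\OO$--module of rank two with the totally positive definite form
$\langle z,w\rangle:=z\bar w+\bar zw$. Two roots of unity $u,u'\in\Lambda$ have Gram
determinant $|1-(u\bar u')^2|^2$. This is a unit if the order of $(u\bar u')^2$ is
divisible by two different primes. Hence $\Lambda$ is unimodular and every such
pair $u,u'$ is a basis.

Choose a positive $\delta\in\OO$ all of whose other conjugates are negative, and
consider the orthogonal sum
$$
 V\;:=\;\Lambda^m\,\oplus\,\OO e_0\qquad\qquad\langle e_0,e_0\rangle\;=\;-\delta
$$
with the inclusions $\iota_1,\ldots,\iota_m:\Lambda\to V$. Hyperbolic space
$\HH:=\HH^{2m}$ is one sheet of the hyperboloid in $\C^m\oplus\R e_0$. Let $o$ be
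its point on $\R e_0$, and orient $\HH$ by $T_o\HH=\C^m$. The subgroup
$G\subset\SO(V)$ preserving $\HH$ is a cocompact arithmetic lattice.

\begin{Theorem}[Orbifolds with Marked Cone Points]
\hfill\label{marked}\break
 Let $N=\ell^a>1$ be a power of a prime $\ell$ with $N$ dividing $R$, put
 $\theta:=e^{2\pi i/N}$, and let $q_1,\ldots,q_m$ be positive integers prime to
 $\ell$. There are a subgroup $\Gamma\subset G$ of finite index and homomorphisms
 $\phi,\psi_1,\ldots,\psi_m:\Gamma\to\Z_N$ such that:
 \begin{enumerate}
  \item Every non--trivial element of $\Gamma$ has at most one fixed point, and
   $\phi$ is injective on every stabilizer.
  \item There are $2^m$ points $x_s$, $s\in\{\pm1\}^m$, in different orbits. The
   stabilizer of $x_s$ is generated by an element $\gamma_s$ with
   $\phi(\gamma_s)=1$ and $\psi_j(\gamma_s)=s_j$, which acts as
   $\mathrm{diag}(\theta^{q_1},\ldots,\theta^{q_m})$ under an oriented isometry
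   $T_{x_s}\HH\cong\C^m$.
  \item For every point $x$ outside these orbits at least one $\psi_j$ vanishes on
   $\Gamma_x$.
 \end{enumerate}
\end{Theorem}

\noindent
We prepare the proof by choosing an integer $b>4m+2$ such that
$$
 \Gamma_0\;:=\;\{\;g\in\SO(V)\;|\;g\equiv1\textrm{ mod }b\;\}
$$
is contained in $G$. This is possible by an argument of Millson and Raghunathan
\cite{mir}. The spinor norm $\SO(V)\to K^*/K^{*2}$ has finite image, as $\SO(V)$ is
finitely generated. For each non--trivial class in the image choose an odd prime
ideal $\mathfrak p$ at which it is not a square, and let $b$ be divisible by all
these ideals. For $g\equiv1$ modulo $\mathfrak p$ the spinor norm is represented
by $\det\frac{1+g}2$ according to \cite{z}. This number is congruent to $1$ and
thus a $\mathfrak p$--adic square. So $\Gamma_0$ has trivial spinor norm, whereas
an element of $\SO(V)$ exchanging the two sheets has negative spinor norm.

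We will use the size of $b$ in the following way. Two elements of $\OO$ which are
congruent modulo $b$, and all of whose conjugates have absolute value at most
$2m+1$, are equal. Indeed their difference divided by $b$ is an algebraic integer
whose norm has absolute value less than $1$.

Call the vectors $\iota_j(u)$, with $u\in\Lambda$ a root of unity, the standard
roots. For a standard root $e$ put
$$
 \VV(e)\;:=\;\{\;v\in V\;|\;\langle v,v\rangle=2,\;\;v\equiv e\textrm{ mod }b\;\}
 \qquad\qquad H_v\;:=\;\HH\cap v^\perp\ .
$$
The hyperplanes $H_v$ form a locally finite family, because the vectors whose
hyperplanes meet a given compact set are bounded at all real places. If $H_v$
meets $H_{v'}$, then all conjugates of $\langle v,v'\rangle$ have absolute value
at most $2$ by the Cauchy--Schwarz inequality. The same holds for any two standard
roots. As in \cite{bhw} we conclude:
\begin{equation}\label{angle}
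 v\in\VV(e),\quad v'\in\VV(e'),\quad H_v\cap H_{v'}\neq\emptyset
 \qquad\Longrightarrow\qquad\langle v,v'\rangle\;=\;\langle e,e'\rangle\ .
\end{equation}
In particular different vectors in $\VV(e)$ have disjoint hyperplanes.

Let $\EE_j$ be the set of $\OO$--linear isometric embeddings $\iota:\Lambda\to V$
congruent to $\iota_j$ modulo $b$. The subspaces
$F_\iota:=\HH\cap\iota(\Lambda)^\perp$ have codimension two. For fixed $j$ they are
pairwise disjoint, by (\ref{angle}) applied to the images of $1$ and $\zeta$. Fix a
root of unity $\omega\in\Lambda$ whose order is the product of two of the primes
$3,5,7$ different from $\ell$. Then $\omega,u$ is a basis of $\Lambda$ for every
$u\in\mu_N$. The second part of the next lemma adapts an argument of Charney and
Davis \cite{cd} for orthogonal hyperplanes.

\begin{Lemma}[Intersections of Hyperplanes]
\hfill\label{inter}\break
 {\rm(a)} Let $v\in\VV(\iota_j\omega)$ and $u\in\mu_N$. The non--empty
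 intersections $H_v\cap H_w$ with $w\in\VV(\iota_ju)$ are exactly the subspaces
 $F_\iota$ with $\iota\in\EE_j$ and $\iota(\omega)=v$.\\
 {\rm(b)} Let $\kappa_j\in\EE_j$ for $j=1,\ldots,m$, and let $x$ lie on all
 $F_{\kappa_j}$. Then there is $g\in\Gamma_0$ with $g\iota_j=\kappa_j$ for all $j$
 and $go=x$.
\end{Lemma}

\proof
If $H_v$ meets $H_w$, then by (\ref{angle}) the assignment $\omega\mapsto v$,
$u\mapsto w$ defines an element $\iota\in\EE_j$ with $F_\iota=H_v\cap H_w$.
Conversely $F_\iota=H_{\iota\omega}\cap H_{\iota u}$. This proves (a).

In (b) the images of the $\kappa_j$ are mutually orthogonal by (\ref{angle}).
Their sum is isometric to the unimodular lattice $\Lambda^m$ and hence an
orthogonal direct summand of $V$. Its complement is projective of rank one and
stably free, thus free. Define $g$ on $\Lambda^m$ by $g\iota_j:=\kappa_j$, and let
$ge_0$ be the generator of the complement for which $\det g=1$. Comparison of Gram
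determinants gives $\langle ge_0,ge_0\rangle=-\delta$, so $g\in\SO(V)$. Write
$ge_0=\lambda+ce_0$ with $\lambda\in\Lambda^m$. For all $\lambda'\in\Lambda^m$ we
have $0=\langle ge_0,g\lambda'\rangle\equiv\langle\lambda,\lambda'\rangle$ modulo
$b$. Unimodularity yields $\lambda\equiv0$, and then $c\equiv\det g=1$. Hence
$g\in\Gamma_0$. In particular $go\in\HH$, and $go=x$ because the $F_{\kappa_j}$ have
only one common point.
\qed

\pfill
\textbf{Proof of Theorem \ref{marked}:}\quad
We first construct $\Gamma$ and $\phi$. Let $e=\iota_j(u)$ with $u\in\mu_N$. The
hyperplanes $H_v$, $v\in\VV(e)$, are disjoint and each of them separates $\HH$. So
there is a unique function $\sigma_e:\HH\to\{0,\pm1\}$ which vanishes exactly on
these hyperplanes, is locally constant elsewhere, changes sign across each of
them, and equals $\sgn\langle\cdot,e\rangle$ near $o$. Define signs $s(v)$ for
$v\in\VV(e)$ and a character $\chi_e:\Gamma_0\to\{\pm1\}$ by
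$$
 \sigma_e\;=\;s(v)\,\sgn\langle\cdot,v\rangle\quad\textrm{near }H_v
 \qquad\qquad\sigma_e\circ g\;=\;\chi_e(g)\,\sigma_e\ .
$$
Then $s(e)=1$ and $s(gv)=\chi_e(g)s(v)$. Let $\Gamma_1\subset\Gamma_0$ be the
common kernel of these finitely many characters.

Let $\rho\in G$ fix $e_0$ and multiply the $j$--th copy of $\Lambda$ by
$\theta^{q_j}$. It permutes the roots $e$ under consideration, and
$\sigma_{\rho e}\circ\rho=\sigma_e$. Hence $\rho$ normalizes $\Gamma_1$ and
$s(\rho v)=s(v)$. Suppose that $\gamma\in\Gamma_0\rho^t$ has finite order. The
traces of $\gamma^n$ and $\rho^{tn}$ are congruent modulo $b$ and have conjugates
of absolute value at most $2m+1$, so they agree for all $n$. Thus $\gamma$ and
$\rho^t$ have the same eigenvalues. For $t\equiv0$ modulo $N$ this means
$\gamma=1$. Otherwise the eigenvalue $1$ is simple and $\gamma$ has a single fixed
point. Therefore
$$
 \Gamma\;:=\;\Gamma_1\rtimes\langle\rho\rangle\qquad\qquad\phi(\,g\rho^t\,)\;:=\;t
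 \quad\textrm{for }g\in\Gamma_1
$$
have the first property.

\pfill
Next we construct $\psi_j$. For $\iota\in\EE_j$ define the type $s(\iota)$ of
$F_\iota$ to be the common value of the signs $s(\iota u)$, $u\in\mu_N$, if they
all agree, and to be $0$ otherwise. Define a normal coordinate $z_\iota:\HH\to\C$
to $F_\iota$ by $\langle z_\iota(x),\lambda\rangle=\langle x,\iota\lambda\rangle$
for $\lambda\in\Lambda$. If $\gamma\in\Gamma$ and $t=\phi(\gamma)$, then
$\iota'(\lambda):=\gamma\iota(\theta^{-tq_j}\lambda)$ lies in $\EE_j$ and
\begin{equation}\label{equi}
 \gamma F_\iota\;=\;F_{\iota'}\qquad\qquad s(\iota')\;=\;s(\iota)
 \qquad\qquad z_{\iota'}\circ\gamma\;=\;\theta^{tq_j}z_\iota\ .
\end{equation}
Cut each hyperplane $H_v$, $v\in\VV(\iota_j\omega)$, along the subspaces
$F_\iota$, $\iota\in\EE_j$, which it contains. By Lemma \ref{inter}(a) all
functions $\sigma_{\iota_ju}$ are constant and non--zero on the interior of each
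piece. Let $C_j$ be the sum of those pieces on which
$$
 \sigma_{\iota_ju}\;=\;\sgn\langle\,i\omega,\,u\,\rangle
 \qquad\textrm{for all }u\in\mu_N
$$
with the pieces in $H_v$ cooriented by $-v$. This locally finite chain is
invariant under $\Gamma_1$, so $Z_j:=\sum_{t=0}^{N-1}\rho^tC_j$ is invariant under
$\Gamma$.

Near $F_\iota$ the hyperplane $H_{\iota\omega}$ is given by $z_\iota\in\R i\omega$,
and $\sigma_{\iota_ju}=s(\iota u)\,\sgn\langle z_\iota,u\rangle$. If $s(\iota)=0$,
then $C_j$ is empty near $F_\iota$. Otherwise $C_j$ is the half hyperplane
$z_\iota\in s(\iota)\,\R_{\geq0}\,i\omega$ there. Its coorientation
$-\omega=i\cdot i\omega$ is counterclockwise for $s(\iota)=1$ and clockwise for
$s(\iota)=-1$. As $q_j$ is prime to $N$, equation (\ref{equi}) gives the following
description of $Z_j$. It is empty near the subspaces of type $0$. Near a subspace
of type $\pm1$ it consists of $N$ half hyperplanes at equal angles, and a small
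counterclockwise loop crosses each of them with sign $s(\iota)$. Elsewhere it has
no boundary.

In particular $Z_j$ is a cycle modulo $N$ in the contractible space $\HH$. For a
point $y$ not on $Z_j$ we may therefore define
$$
 \psi_j(\gamma)\;:=\;q_j^{-1}\,\Big(\,\textrm{intersection number of $Z_j$ with a
 path from $y$ to $\gamma y$}\,\Big)\;\in\;\Z_N\ .
$$
By the invariance of $Z_j$ this is a homomorphism independent of $y$.

Call $x\in\HH$ marked of type $s\in\{\pm1\}^m$ if for every $j$ it lies on a
subspace $F_\iota$, $\iota\in\EE_j$, of type $s_j$. If $x$ is not marked, then some
$Z_j$ has no boundary in a small ball about $x$. Paths inside this ball define an
integer valued homomorphism on $\Gamma_x$ which lifts $q_j\psi_j$. It vanishes
because $\Gamma_x$ is finite. So the third property holds at all unmarked points.

\pfill
It remains to count the marked points. By Lemma \ref{inter}(b) those of type $s$
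are the points $go$ with $g\in\Gamma_0$ and
\begin{equation}\label{coset}
 \chi_{\iota_ju}(\,g\,)\;=\;s_j\qquad\textrm{for all $j$ and all }u\in\mu_N\ .
\end{equation}
If (\ref{coset}) has a solution, then its solutions form a single coset of
$\Gamma_1$. To find one, fix $j$ and consider the geodesic
$$
 c\;:=\;H_{\iota_j\omega}\;\cap\;\bigcap_{n\neq j}F_{\iota_n}
$$
through $o$. The elements of $\Gamma_0$ which fix $\iota_j(\omega)$ and all vectors
in $\iota_n(\Lambda)$, $n\neq j$, act on $c$ as a discrete group of translations.
This group is commensurable with the orthogonal group of a binary lattice which is
indefinite at exactly one real place of $K\neq\Q$. By Dirichlet's unit theorem it
is infinite, hence infinite cyclic with a generator $g_j$.

Suppose that $x\in c$ lies on $F_\iota$ for some $\iota\in\EE_j$. Then
$\iota(\omega)=\iota_j(\omega)$ by (\ref{angle}). Lemma \ref{inter}(b), applied to
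$\iota$ and the $\iota_n$ with $n\neq j$, shows that $x$ is the image of $o$ under a
power of $g_j$. By Lemma \ref{inter}(a) the zeros of $\sigma_{\iota_ju}$ on $c$ are
therefore exactly these images of $o$. The sign changes at each of them, since $c$
crosses the corresponding hyperplane transversally. So $\chi_{\iota_ju}(g_j)=-1$
for all $u\in\mu_N$. For $n\neq j$ we have $\chi_{\iota_nu}(g_j)=1$, because $g_j$
fixes $\iota_n(u)$. Consequently the product of the $g_j$ with $s_j=-1$ solves
(\ref{coset}).

The marked points of type $s$ thus form exactly one $\Gamma_1$--orbit. By
(\ref{equi}) this orbit is invariant under $\Gamma$. For $x_s=go$ in it we find an
element $\gamma_s\in\Gamma_{x_s}$ with $\phi(\gamma_s)=1$, which generates the
stabilizer by the first property. Since $g$ preserves the orientation, the
functions $z_{g\iota_1},\ldots,z_{g\iota_m}$ are oriented coordinates at $x_s$. By
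(\ref{equi}) the element $\gamma_s$ multiplies them by
$\theta^{q_1},\ldots,\theta^{q_m}$. A path near $x_s$ which turns the $j$--th
coordinate through the angle $2\pi q_j/N$ crosses $Z_j$ exactly $q_j$ times with
sign $s_j$. Hence $\psi_j(\gamma_s)=s_j$.
\qed

\pfill
Define integers $c_n$ by $\sum_{n=-m}^mc_nX^n:=(X-2+X^{-1})^m$. For $N=\ell^a$ and
$q=(q_1,\ldots,q_m)$ as in the theorem consider the class
\begin{equation}\label{xi}
 \Xi(\,N,q\,)\;:=\;\sum_{n=-m}^mc_n\;[\;S_N(\,q_1,\ldots,q_m,\,1+\ell n\,)\;]\ .
\end{equation}
Note that it does not depend on $R$ or on any other arithmetic choice.

\begin{Corollary}[Cancellation of the Unmarked Cone Points]
\hfill\label{cancel}\break
 If $N$ divides $R$, then both $\Xi(N,q)$ and $-\Xi(N,q)$ are finite sums of
 classes $[\Sigma_\tau]$, where $\Sigma=\HH/\Delta$ for a torsion free subgroup
 $\Delta\subset G$ of finite index and $\tau$ is induced by an element of $G$.
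\end{Corollary}

\proof
For $\epsilon\in\{0,1\}^m$ put $\phi_\epsilon:=\phi+\ell\sum\epsilon_j\psi_j$. The
stabilizers in $\Gamma$ are $\ell$--groups, and $\phi_\epsilon$ agrees with $\phi$
on elements of order $\ell$. So $\phi_\epsilon$ is injective on all stabilizers.
It is surjective, because $\Gamma_{x_s}$ has order $N$. Apply Lemma \ref{torus} to
each $\phi_\epsilon$ and add the results with the signs $(-1)^{m-\sum\epsilon_j}$.
The summand at an unmarked point is independent of some $\epsilon_j$ and cancels.
The summand at $x_s$ is $[S_N(q,1+\ell\sum\epsilon_js_j)]$. Summing over $s$ and
$\epsilon$ we obtain (\ref{xi}), since
$$
 \sum_{s,\,\epsilon}(-1)^{m-\sum\epsilon_j}\,X^{\sum\epsilon_js_j}
 \;=\;(\,X-2+X^{-1}\,)^m\ .
$$
Negative signs are absorbed by replacing $\tau$ with $\tau^{-1}$.
\qed

\section{Prescribed Values of Pontryagin Integrals}\label{values}
In this section we realize all sums of the mapping tori in Corollary \ref{cancel}
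by mutations with connected result. Theorem \ref{main} is then reduced to a
calculation with finite differences.

\pfill
Let $V'$ be the orthogonal sum of $V$ and a copy of $\OO$ spanned by a vector of
norm $1$. The corresponding hyperbolic space $\HH'$ has dimension $4k-1$ and
contains $\HH$ as a hyperplane. The subgroup $G'\subset\SO(V')$ preserving $\HH'$
is a cocompact arithmetic lattice containing $G$. We use two known results.
\begin{itemize}
 \item Every torsion free subgroup of finite index in $G$ is contained in a
  torsion free subgroup of finite index in $G'$. This is the embedding theorem of
  Kolpakov, Reid and Slavich \cite{krs} in the form stated in
  \cite[Theorem 4.2]{ch}, after intersecting the resulting lattice with $G'$.
 \item There is a subgroup $G''\subset G'$ of finite index such that every convex
  cocompact subgroup of $G''$ is a retract of a subgroup of finite index in $G''$.
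  This is due to Bergeron, Haglund and Wise \cite{bhw}, building on \cite{h}.
\end{itemize}

\begin{Lemma}[Homologically Injective Embeddings]
\hfill\label{embed}\break
 Let $\Delta_0\subset\Delta\subset G$ be torsion free subgroups of finite index.
 There is a torsion free subgroup $\Theta\subset G'$ of finite index such that
 $M=\HH'/\Theta$ contains disjoint totally geodesic copies of $\Sigma=\HH/\Delta$
 and $\Sigma_0=\HH/\Delta_0$. The inclusions are induced by elements of $G'$, and
 $H_d(\Sigma\sqcup\Sigma_0)\to H_d(M)$ is injective for all $d>0$.
\end{Lemma}

\proof
Choose a torsion free subgroup $A\subset G'$ of finite index containing $\Delta$,
and a loxodromic element of $A$ whose fixed points $\xi_\pm$ are not on the sphere
at infinity of $\HH$. Outside this sphere $\Delta$ acts freely and properly
discontinuously on the closed ball. So the points $\xi_\pm$ have closed half space
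neighborhoods $B_\pm$ which are disjoint from the closure of $\HH$ and from their
own non--trivial $\Delta$--translates. A suitable high power $g$ of the loxodromic
element maps the complement of $B_-$ into $B_+$. Then $g^{-1}$ maps the closure of
the complement of $B_+$ to a half space $B'\subset B_-$.

Remove the interior of $B_+$ from $\HH'/\Delta$ and that of $B'$ from
$\HH'/\Delta_0$, and identify the boundary hyperplanes by $g$. By Klein's
combination theorem the result is $\HH'/H$, where $H=\Delta*g\Delta_0g^{-1}$ is a
convex cocompact subgroup of $A$. It contains $\Sigma$ and $\Sigma_0$ disjointly
and is homotopy equivalent to their wedge.

Let $A'\subset A\cap G''$ be a normal subgroup of finite index in $A$, and put
$H':=H\cap A'$. Then $H'$ is a retract of a subgroup $A_0\subset A'$ of finite
index. Retracts of residually finite groups are closed in the profinite topology,
so there are subgroups $A_0\supset A_1\supset\ldots$ of finite index with
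intersection $H'$. We replace each $A_t$ by the intersection of its finitely many
$H$--conjugates, which still contains $H'$. The products $\Theta_t:=A_tH$ are then
subgroups of $A$ with intersection $H$, and $\Theta_t/A_t\cong H/H'$.

The retraction shows that $H_d(H')\to H_d(A_t)$ is injective. Over $\Q$ taking
coinvariants under the finite group $H/H'$ is exact, so $H_d(H)\to H_d(\Theta_t)$
is injective as well. Finally the compact set $\Sigma\sqcup\Sigma_0\subset\HH'/H$
embeds in $\HH'/\Theta_t$ for large $t$ by the argument of Scott \cite{s}. Only
finitely many elements of $A\setminus H$ fail to move a compact lift off itself,
and none of them lies in $\Theta_t$ for large $t$.
\qed

\begin{Theorem}[Hyperbolic Representatives]
\hfill\label{repr}\break
 Every integer combination of the classes $\Xi(N,q)$ is the class of a connected
 closed oriented hyperbolic manifold, arithmetic of simplest type. There are such
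 representatives in infinitely many commensurability classes.
\end{Theorem}

\proof
Let $R$ be a multiple of $105$ and of all the prime powers $N$ involved. By
Corollary \ref{cancel} the given class is a sum $\sum_{i=1}^n[(\Sigma_i)_{\tau_i}]$
with $\Sigma_i=\HH/\Delta_i$. Adding a cancelling pair we may assume $n\geq1$. Put
$\Delta_0:=\bigcap\Delta_i$, and let $M_i\supset\Sigma_i\sqcup\Sigma_0$ be given by
Lemma \ref{embed}. We realize $-M_i$ by conjugating the fundamental group of $M_i$
with the reflection in $\HH$, which normalizes $G'$ and centralizes $G$. The
manifold
$$
 X\;:=\;M_1\,\sqcup\,-M_1\,\sqcup\,\ldots\,\sqcup\,M_n\,\sqcup\,-M_n
$$
has class zero. Let $\Sigma\subset X$ be the union of the hypersurfaces
$\Sigma_i\subset M_i$ and of all $2n$ copies of $\Sigma_0$, each oriented as a
quotient of $\HH$. Let $\tau$ act by $\tau_i$ on $\Sigma_i$ and permute the copies
of $\Sigma_0$ cyclically by identity maps. Lemma \ref{mutant} gives
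$$
 [\,X^\tau\,]\;=\;[\,X\,]+\sum_{i=1}^n[\,(\Sigma_i)_{\tau_i}\,]
 +[\,\Sigma_0\times S^1\,]\;=\;\sum_{i=1}^n[\,(\Sigma_i)_{\tau_i}\,]\ .
$$
As $H_{2m}(\Sigma)\to H_{2m}(X)$ is injective, every component of $X$ stays
connected when it is cut along $\Sigma$. The cyclic permutation joins these $2n$
pieces, so $X^\tau$ is connected. All pieces have charts to $\HH'$ with transition
maps in $G'$, and in these charts the gluing maps are elements of $G'$, too. Hence
the holonomy group of $X^\tau$ is a cocompact subgroup of $G'$ and has finite
index. The field $K$ is an invariant of its commensurability class \cite{v}, and
the degree of $K$ tends to infinity with $R$.
\qed

\noindent
The $\eta$--invariants of these manifolds are explicit. By (\ref{aps}) they are
the corresponding integer combinations of the $\eta$--invariants of the lens
spaces in (\ref{xi}), which are the cotangent sums calculated in \cite{aps2}.

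\pfill
\textbf{Proof of Theorem \ref{main}:}\quad
Let $E\subset\Hom(\PP,\Q)\times\Z$ be the group of all pairs $(\pi_W,\sign W)$ for
which $\pi_W$ is rational and $[\partial W]$ is an integer combination of the
classes $\Xi(N,q)$. By Theorem \ref{repr} we can attach a neutral cobordism to any
such $W$ and obtain a boundary of the required kind. So we have to show that $E$
is the whole group.

Let $E'\subset\Hom(\PP,\Q)$ be its projection. According to Thom \cite{t} the
oriented cobordism group in dimension $4k-1$ has finite order $h$, and the
Pontryagin numbers of closed $4k$--manifolds form a subgroup of finite index $t$
in $\Hom(\PP,\Z)$. In particular $E'$ contains $t\,\Hom(\PP,\Z)$.

Fix $N=\ell^a$ and $q$, and let $W$ be a filling of $h$ copies of the union of lens
spaces in (\ref{xi}). Put
$$
 D\;:=\;\prod_{n=-m}^m(1+\ell n)\qquad\qquad d\;:=\;q_1\cdots q_m\,D\;\neq\;0\ .
$$
Lemma \ref{lens} yields
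$$
 d\;\pi_W(P)\;\equiv\;-\,\frac{hD}N\,\sum_{n=-m}^mc_n\,
 \frac{P(\,q,\,1+\ell n\,)}{1+\ell n}\qquad\textrm{mod }\Z\ .
$$
The sum is the central difference of order $2m$ and step $\ell$ of the function
$y\mapsto P(q,y)/y$ at $y=1$. This function differs from $P(q,0)/y$ by a polynomial
of degree at most $2k-1=m$, which the difference annihilates. The difference of
$1/y$ is $(2m)!\,\ell^{2m}/D$. Therefore
\begin{equation}\label{value}
 d\;\pi_W(P)\;\equiv\;-\,h\,(2m)!\;\ell^{2m-a}\,P(\,q,0\,)\qquad\textrm{mod }\Z\ .
\end{equation}
In particular $\pi_W$ is rational. Write $e_q(P):=P(q,0)$. Multiplying
(\ref{value}) by $t$ we see that $E'$ contains $t\,h\,(2m)!\,\ell^{2m-a}e_q$ for
every $a\geq1$.

For a fixed prime $\ell$ the functionals $e_q$ span $\Hom(\PP,\Q)$. Indeed the
tuples $q$ of positive integers prime to $\ell$ are Zariski dense, and the first
$k$ elementary symmetric functions of $m\geq k$ variables are algebraically
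independent. So there is a positive integer $n_\ell$ with
$$
 n_\ell\;\Hom(\,\PP,\,\Z[{\textstyle\frac1\ell}]\,)\;\subset\;E'\ .
$$
The quotient $\Hom(\PP,\Q)/E'$ is a divisible torsion group. Its $\ell$--primary
part is the image of $t\,\Hom(\PP,\Z[\frac1\ell])$ and hence is annihilated by
$n_\ell$. A divisible group of finite exponent is zero. As $\ell$ was arbitrary,
$E'=\Hom(\PP,\Q)$.

It follows that the quotient of $\Hom(\PP,\Q)\times\Z$ by $E$ is cyclic, generated
by the class of $(0,1)$. A cyclic group has no non--zero divisible subgroup, so
$E$ contains $\Hom(\PP,\Q)\times\{0\}$. Since $\C P^{2k}$ has signature $1$, the
group $E$ contains $(0,1)$ as well. This proves the existence statement.

For the converse let $M$ be a connected closed oriented arithmetic hyperbolic
$(4k-1)$--manifold of simplest type. The reflection in a hyperplane defined over
the field of its quadratic form commensurates $\pi_1(M)$. It normalizes the
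intersection of $\pi_1(M)$ with its conjugate, so a cover $M'$ of some finite
degree $n$ has an orientation reversing isometry. Hence
$2n\,\widehat P[M]=2\,\widehat P[M']=0$ in $\R/\Z$ for all $P\in\PP$. Applied to the
components of $\partial W$ this shows that $\pi_W$ is rational.
\qed

\end{document}
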